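\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\A{\overline A}
\def\M{\overline M}
\def\cM{\overline{\mathcal M}}
\def\cO{\mathcal O}
\def\bQ{\mathbb Q}
\def\bC{\mathbb C}
\def\bP{\mathbb P}
\def\B{\mathbf B}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Log canonical models of $\A_4$]{The log minimal model program for the moduli space of abelian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14K10, 14E30; Secondary 14H10, 11F46}
\keywords{abelian variety, log canonical model, Torelli map, Siegel modular form}

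\begin{abstract}
We find all the steps of the log minimal model program for the perfect cone compactification $\A_4$. The model $\A_4(s)$ of slope $s$ undergoes six flips, at $s=12,10,9,44/5,26/3,60/7$, and at $s=17/2$ the Jacobian divisor is contracted to a point. For $8/17<\alpha\le 19/29$, the Torelli map embeds the Hassett--Keel model $\M_4(\alpha)$ in $\A_4(13/(2-\alpha))$. To obtain these embeddings, we prove that a Teichm\"uller modular form of genus four vanishing to order $n\ge2$ along $\Delta_0$ is the restriction of a Siegel modular form of the same weight vanishing to order $n$ at the boundary.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we run the log minimal model program for the moduli space of complex principally polarized abelian fourfolds. Let $\A_g$ be the perfect cone compactification of $A_g$, with Hodge class $L$ and boundary $D$, and put
\[
\A_g(s)=\Proj\bigoplus_{n\ge0}H^0\big(\A_g,\,n(sL-D)\big).
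\]
Since $K_{\A_4}=5L-D$, the space $\A_4(s)$ is the log canonical model of the pair $(\A_4,(1-5/s)D)$. The two ends of the program are known. The divisor $sL-D$ is ample exactly for $s>12$ \cite{HS,SB}. On $\A_4$ it is movable exactly for $s\ge17/2$, and effective exactly for $s\ge 8$ \cite{SM,GIMS}. By \cite{BCHM}, finitely many flips occur between $12$ and $17/2$, but general theory does not say how many there are, where they occur, or what they flip. We answer these questions by a comparison with the Hassett--Keel models
\[
\M_4(\alpha)=\Proj\bigoplus_{n\ge0}H^0\big(\cM_4,\,n(K_{\cM_4}+\alpha\delta)\big).
\]

\begin{theorem}\label{T:main}
\begin{enumerate}
\item For $s>17/2$, the model $\A_4(s)$ changes at exactly six values of $s$, each time by a flip:
\[
\xymatrix@C=1.9pc{
\A_4 \ar@{-->}[r]^-{12} & X_1 \ar@{-->}[r]^-{10} & X_2 \ar@{-->}[r]^-{9} & X_3 \ar@{-->}[r]^-{44/5} & X_4 \ar@{-->}[r]^-{26/3} & X_5 \ar@{-->}[r]^-{60/7} & X_6 .}
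\]
\item There is a birational morphism $X_6\to\A_4(17/2)$ which contracts the Jacobian divisor to a point and is an isomorphism elsewhere. Its target is a klt Fano variety of Picard number one, equal to $\A_4(s)$ for $8<s\le17/2$.
\item For $8/17<\alpha\le19/29$, the Torelli map extends to a closed embedding
\[
\M_4(\alpha)\hookrightarrow\A_4\big(13/(2-\alpha)\big).
\]
\end{enumerate}
\end{theorem}

The \emph{Jacobian divisor} of a model of $A_4$ is the birational transform of the closure of the locus of Jacobians. The six flipping loci are listed in Remark~\ref{R:loci}. By (3), the points of the Jacobian divisor of $X_2,\dots,X_6$ represent curves. We do not give a modular meaning to the new points lying off this divisor.

The main theorem rests on an extension theorem for modular forms. Sections of $kL-nD$ are the Siegel modular forms of weight $k$ that vanish to order at least $n$ at the boundary, and sections of $k\lambda$ on $\cM_4$ are the Teichm\"uller modular forms of weight $k$.

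\begin{theorem}\label{T:ext}
For all integers $k$ and $n\ge2$, the restriction map
\[
H^0(\A_4,\,kL-nD)\longrightarrow H^0(\cM_4,\,k\lambda-n\delta_0)
\]
is surjective.
\end{theorem}

This also determines the stable base loci in $A_4$. Recall that the \emph{slope} of a cusp form is its weight divided by its vanishing order.

\begin{corollary}\label{C:base}
The least slope of a Siegel cusp form that does not vanish at $x\in A_4$ is
\[
\begin{array}{cl}
12 & \text{if $x\in A_1\times A_3$,}\\
10 & \text{if $x$ is a product of two indecomposable abelian surfaces,}\\
9 & \text{if $x$ is the Jacobian of a smooth hyperelliptic curve,}\\
60/7 & \text{if $x$ is the Jacobian of a smooth canonical curve on a quadric cone,}\\
17/2 & \text{if $x$ is the Jacobian of any other smooth curve,}\\
8 & \text{otherwise.}
\end{array}
\]
\end{corollary}

The reason for these results is that the Jacobian divisor $J$ satisfies $K_{\A_4}+J=13L-2D$, whereas $K_{\cM_4}=13\lambda-2\delta$. Adjunction therefore relates the two programs, up to the divisors $\Delta_1$ and $\Delta_2$ that the Torelli map contracts. Much of our work goes into these two divisors. We take as input the Hassett--Keel program in genus four, which is due to Hassett and Hyeon \cite{HH1,HH2}, Hyeon and Lee \cite{HL2}, Alper, Fedorchuk and Smyth \cite{AFS}, Fedorchuk \cite{Fed}, and Casalaina-Martin, Jensen and Laza \cite{CMJL}, and which was completed by Ascher, DeVleming, Liu and Wang \cite{ADLW}.

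For $g=2,3$ the Torelli map is birational, and the models of $A_g$ can be studied as models of $M_g$ \cite{Has,HL1}. For larger $g$, the problem of running the log minimal model program and finding its models is among the motivations of Grushevsky, Ibukiyama, Mondello and Salvati Manni \cite{GIMS}. They apply a differential operator to the Schottky form and obtain a Siegel form of weight $34$ that extends the equation of the Gieseker--Petri divisor. This is the case $(k,n)=(34,4)$ of Theorem~\ref{T:ext}. Teichm\"uller and Siegel forms of genus three are compared in \cite{CFG}, and extensions of the Torelli map to other compactifications of $M_g$ are studied in \cite{HKS}. Recently, Wang \cite{Wang} proved that $\A_6$ is a Mori dream space.

\section{Abelian fourfolds and curves of genus four}\label{S:setup}

We work over $\bC$. Slopes $s$ are rational, and in section rings we take only sufficiently divisible degrees. The classes $\lambda,\delta_0,\delta_1,\delta_2$ on the stack $\cM_4$ are also regarded as $\bQ$-divisor classes on $\M_4$, and vanishing orders along $\delta_i$ are measured on the stack. A class and its push forward under a birational contraction have the same name. We put $X=\A_4$ and
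\[
N_s=sL-D,\qquad \Lambda_s=s\lambda-\delta_0,
\]
and we write $\B(\cdot)$ for the stable base locus.

\subsection{The flips of $\A_4$}
The variety $X$ is $\bQ$-factorial, its rational class group has basis $L,D$, and $K_X=5L-D$ \cite{Mum,SB}. The pair $(X,D)$ is log canonical, because it is a quotient of a toroidal pair by a finite group that acts freely in codimension one away from the boundary. As $X\setminus D$ has quotient singularities, $X$ is klt. The prime divisor $J$ is cut out by the Schottky form and has class $8L-D$ \cite{Igusa,HaHu}.

\begin{lemma}\label{L:mmp}
There are numbers $\infty=s_0>s_1=12>\dots>s_{r+1}=17/2$ and flips $X=X_0\dashrightarrow\dots\dashrightarrow X_r$ of projective $\bQ$-factorial klt varieties with the following properties, where $J_i\subset X_i$ is the Jacobian divisor.
\begin{enumerate}
\item On $X_i$, the divisor $N_s$ is ample for $s_{i+1}<s<s_i$ and semiample for $s_{i+1}\le s\le s_i$.
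\item The morphism on $X_i$ defined by $N_{s_{i+1}}$ contracts a curve, and every contracted curve lies in $J_i$. For $i=r$, it is a divisorial contraction with exceptional locus $J_r$.
\item If $s<s_i$, then $X\dashrightarrow X_i$ is an open immersion on $X\setminus\B(N_s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $K_X$ is not pseudoeffective, the $K_X$-minimal model program with scaling of the ample divisor $N_{13}$ ends in a Mori fibre space \cite{BCHM}. Let $X_r$ be the first model on which the extremal contraction is not small. Each of $X_0,\dots,X_r$ has Picard number two, and (1) describes its nef cone. The class $N_{s_{r+1}}$ lies on the boundary of the movable cone, so $s_{r+1}=17/2$. This class is big, so the last contraction is divisorial.

A curve on $X_i$ of degree zero for $N_{s_{i+1}}$ has positive degree for $L$. It therefore has negative degree for all $N_s$ with $s<s_{i+1}$, and in particular for $J_i\sim N_8$. This proves (2). It also shows that for $s<s_i$, each of the first $i$ flipping loci lies in the stable base locus of $N_s$ on its model, which gives (3).
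\end{proof}

Our task is to find the numbers $s_i$ and the divisors $J_i$.

\subsection{The Torelli map}
The Torelli map extends to a morphism $t:\M_4\to X$ with image $J$ \cite{AB}. It contracts $\Delta_1$ and $\Delta_2$, and satisfies $t^*L=\lambda$ and $t^*D=\delta_0$.

\begin{lemma}\label{L:U}
There is a smooth open set $U\subset\M_4$, meeting every prime divisor other than $\Delta_1$ and $\Delta_2$, which $t$ maps isomorphically onto an open subset of $J$. Along this subset $X$ is smooth, and $L$ and $D$ restrict to the line bundles $\lambda$ and $\delta_0$.
\end{lemma}

\begin{proof}
Since $t$ is proper, it is a closed immersion over a neighbourhood of any point whose fibre is a single reduced point.

The general point of a divisor in $M_4$ is a curve without automorphisms, and in particular it is not hyperelliptic. The global and local Torelli theorems show that the fibre through it is a reduced point. The automorphism group of its Jacobian is $\pm1$.

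The general point of $\Delta_0=t^{-1}(D)$ is a general genus three curve $C$ with two general points $p,q$ identified. Its image is the point $\pm(p-q)$ of the Kummer variety of $C$, whose stabilizer is again $\pm1$. As $C$ is not hyperelliptic, this point determines $\{p,q\}$, so $t|_{\Delta_0}$ is birational onto its image. Together with $t^*D=\delta_0$, this shows that the fibre is a reduced point.

Finally, $-1$ acts trivially on the determinant of the Hodge bundle, which has rank four. So $L$ is a line bundle at all these points.
\end{proof}

\subsection{The Hassett--Keel program}
The divisor $K_{\cM_4}+\alpha\delta$ is a positive multiple of $s\lambda-\delta$ with $s=13/(2-\alpha)$. The critical values are
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccccc}
\alpha & \frac9{11} & \frac7{10} & \frac23 & \frac{19}{29} & \frac59 & \frac{23}{44} & \frac12 & \frac{29}{60} & \frac8{17}\\ \hline
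s & 11 & 10 & \frac{39}4 & \frac{29}3 & 9 & \frac{44}5 & \frac{26}3 & \frac{60}7 & \frac{17}2
\end{array}
\]
\cite[Theorem~1.2]{ADLW}. For $\alpha>8/17$, the map $\M_4\dashrightarrow\M_4(\alpha)$ is a birational contraction to a normal variety on which $s\lambda-\delta$ is ample, and it preserves the section ring of $s\lambda-\delta$. The program begins
\[
\xymatrix@C=1.1pc@R=1.2pc{
\M_4 \ar[r]^-{T} & Y_1 \ar[dr] && Y_2 \ar[dl]\ar[dr] && Y_3 \ar[dl]\ar[r] & Y_4\\
&& \M_4(\frac7{10}) && \M_4(\frac23)
}
\]
and we use the following facts.

\begin{theorem}\label{T:HK}
\begin{enumerate}
\item \cite{HH1} The space $Y_1$ of pseudostable curves is $\bQ$-factorial. The morphism $T$ has exceptional locus $\Delta_1$, with $T^*\lambda=\lambda+\delta_1$ and $T^*\delta_0=\delta_0+12\delta_1$.
\item \cite{HH2}, \cite[\S2]{HL2} The class $10\lambda-\delta_0-\delta_2$ is semiample on $Y_1$ and on $Y_2$. The space $Y_2$ has finite quotient singularities. Its locus of tacnodal curves has codimension three, and the complement of this locus is an open subset of $Y_1$.
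\item \cite[Theorem~1.1]{HL2}, \cite{AFS} Both morphisms to $\M_4(2/3)$ are small. The exceptional locus of $Y_2\to\M_4(2/3)$ is contained in $\Delta_2$.
\item \cite[Theorem~1.1]{ADLW} The exceptional locus of $Y_3\to Y_4$ is $\Delta_2$. We have $Y_4=\M_4(\alpha)$ for $5/9<\alpha\le19/29$, and $M_4$ is an open subset of $Y_4$.
\item \cite{ADLW,CMJL,Fed} For $8/17<\alpha\le5/9$ and small $\epsilon>0$, the morphism $\M_4(\alpha+\epsilon)\to\M_4(\alpha)$ fails to be an isomorphism exactly when $\alpha=5/9$, $23/44$, $1/2$ or $29/60$. Smooth non-hyperelliptic curves are untouched for $\alpha>29/60$, and at $\alpha=29/60$ the Gieseker--Petri divisor is contracted.
\end{enumerate}
\end{theorem}

By (1), we have on $\M_4$
\begin{equation}\label{E:tail}
\Lambda_s=T^*\Lambda_s+(12-s)\delta_1 .
\end{equation}
Thus for $s\le12$, the sections of $n\Lambda_s$ are the same on $\M_4$ and on $Y_1$, and they vanish to order at least $n(12-s)$ along $\delta_1$.

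\subsection{Integral sections}
We first show that forms extend up to integral dependence. The following fact is standard.

\begin{lemma}\label{L:int}
Let $N$ be a $\bQ$-Cartier divisor on a normal projective variety, and let $V$ be a graded subalgebra of its section ring whose elements of positive degree have no common zero. Then a rational section of $nN$ is regular if and only if it is integral over $V$.
\end{lemma}

\begin{proof}
A section that is integral over $V$ has no poles, by normality. Conversely, some graded piece of $V$ defines a morphism to a projective space. Pushing forward along it shows that the section ring is a finite module over the algebra generated by that piece.
\end{proof}

\begin{definition}
A rational section $f$ of $k\lambda-n\delta_0$ is \emph{integral} if it satisfies an equation
\[
f^d+t^*G_1\,f^{d-1}+\dots+t^*G_d=0,\qquad G_j\in H^0\big(X,\,j(kL-nD)\big).
\]
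\end{definition}

Equivalently, $f$ is integral over the bigraded ring of restrictions of Siegel forms. Hence integral sections are regular, their products are integral, and a section which is integral over a ring of integral sections is integral.

Let $S_i$ be the normalization of $J_i$. It has a dense open set in common with $U$, so rational sections of $nN_s$ on $S_i$ are the same as rational sections of $n\Lambda_s$ on $\M_4$. By Lemmas~\ref{L:mmp}(1) and~\ref{L:int},
\begin{equation}\label{E:Si}
H^0(S_i,nN_s)=\{\text{integral sections of }n\Lambda_s\}\qquad\text{for } s_{i+1}\le s\le s_i .
\end{equation}

\begin{theorem}\label{T:adj}
Let $17/2<s<12$. A section of $n\Lambda_s$ on $\M_4$ that vanishes to order at least $n$ along $\delta_2$ is integral.
\end{theorem}

The proof is by adjunction and is given in \S\ref{S:adj}.

\section{Identification of the Jacobian divisors}

Put
\[
R(s)=\bigoplus_{n\ge0}H^0(\M_4,n\Lambda_s),\qquad Z(s)=\Proj R(s).
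\]
Given a birational contraction $\M_4\dashrightarrow Y$, we say that $R(s)$ is \emph{free on $Y$} if $\Lambda_s$ is $\bQ$-Cartier on $Y$ and the elements of $R(s)$ of positive degree have no common zero there. In that case $R(s)$ is the full section ring of $\Lambda_s$ on $Y$, by Lemma~\ref{L:int} and the normality of $\M_4$.

We identify $J_i$ with $Z(s)$, for $s_{i+1}<s<s_i$, in three steps:
\begin{itemize}
\item[(i)] $R(10)$ is free on $Y_1$ and on $Y_4$;
\item[(ii)] $Z(s)$ is the normalization of $J_i$;
\item[(iii)] $J_i$ is normal.
\end{itemize}

\subsection{$R(10)$ is free on $Y_1$ and on $Y_4$}\label{S:ten}
We need one explicit modular form. It is built from theta constants, in the manner of Weissauer \cite{Wei}.

\begin{lemma}\label{L:F}
There is a form $F\in H^0(X,400L-40D)$ that does not vanish at a general product of two abelian surfaces.
\end{lemma}

\begin{proof}
Identify the even characteristics with the even quadratic forms $q$ on the symplectic space $\mathbb F_2^8$. The group $\Sp_8(\mathbb Z)$, acting in weight $4$, permutes the functions $\theta_q^8$. There is a nonzero vector $e$, the vanishing cycle, such that $\theta_q^8$ vanishes to order one along the standard boundary component whenever $q(e)=1$.

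An orthogonal splitting $\mathbb F_2^8=V_1\oplus V_2$ with $\dim V_j=4$ determines the set $\Sigma$ of the $100$ forms that are even on both summands. Let
\[
F=\sum_\Sigma\ \prod_{q\in\Sigma}\theta_q^8 ,
\]
the sum being over all such sets. This is a modular form of weight $400$.

On $V_j$, exactly four of the ten even forms take the value $1$ at a given nonzero vector. So the number of $q\in\Sigma$ with $q(e)=1$ is $40$ if $e$ lies in a summand, and $48$ otherwise. Hence $F$ vanishes to order at least $40$.

At a general product of two surfaces, the nonzero theta constants are exactly those of one set $\Sigma$. So exactly one term of $F$ is nonzero there.
\end{proof}

As in \cite[\S3]{HL2}, we now write our divisor so that only $\Delta_2$ can carry base points, and we examine $\Delta_2$ through its product decomposition.

\begin{lemma}\label{L:Y1}
The section $t^*F$ of $40\Lambda_{10}$ has no zero on $\Delta_2\subset Y_1$. The integral elements of $R(10)$ have no common zero on $Y_1$.
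\end{lemma}

\begin{proof}
The composite $\M_{2,1}\times\M_{2,1}\to\M_4\to Y_1$ has image $\Delta_2$. By \eqref{E:tail}, it pulls $\Lambda_{10}$ back to the sum of the classes $10\lambda-\delta_0-2\delta_1$ of the two factors. These are zero by Mumford's relation on $\M_2$. By Lemma~\ref{L:F}, the pull back of $t^*F$ is a nonzero section of a torsion line bundle, so it vanishes nowhere.

On $Y_1$ we have
\begin{equation}\label{E:ten}
\Lambda_{10}=(10\lambda-\delta_0-\delta_2)+\delta_2,
\end{equation}
and the first term is semiample. Thus the sections of $n\Lambda_{10}$ that vanish to order at least $n$ along $\delta_2$ have no common zero outside $\Delta_2$. They are integral by Theorem~\ref{T:adj}, and $t^*F$ is integral by definition.
\end{proof}

\begin{lemma}\label{L:Y4}
$R(10)$ is free on $Y_4$.
\end{lemma}

\begin{proof}
Since $Y_2$ is $\bQ$-factorial, the zero set of $t^*F$ on $\Delta_2\subset Y_2$ is either empty or of codimension two in $Y_2$. By Lemma~\ref{L:Y1}, it lies in the tacnodal locus, which has codimension three. So it is empty. Now \eqref{E:ten} shows that $R(10)$ is free on $Y_2$. The resulting morphism $Y_2\to Z(10)$ sends $\Delta_2$ to a point, because $t^*F$ trivializes $40\Lambda_{10}$ on $\Delta_2$.

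By Theorem~\ref{T:HK}(3) and the rigidity lemma, this morphism factors through $\M_4(2/3)$. We obtain a morphism $Y_3\to Z(10)$, which again sends $\Delta_2$ to a point. By Theorem~\ref{T:HK}(4), it factors through $Y_4$. Thus the moving part of the linear system given by $R(10)$ on $Y_4$ has no base point. There is no fixed part, since every divisor of $Y_4$ is the birational transform of a divisor of $Y_2$.
\end{proof}

\subsection{$Z(s)$ is the normalization of $J_i$}

\begin{proposition}\label{P:Z}
For $17/2<s\le12$, every homogeneous element of $R(s)$ is integral. Moreover:
\begin{enumerate}
\item for $10\le s\le12$, the ring $R(s)$ is free on $Y_1$, and $Z(s)$ is constant on $10<s<12$;
\item for $9<s<10$, the ring $R(s)$ is free on $Y_4$, and $Z(s)=Y_4$;
\item for $17/2<s\le29/3$, the ring $R(s)$ is free on $Z(s)=\M_4(2-13/s)$;
\item $Z(17/2)$ is a point, and $R(s)=\bC$ for $s<17/2$.
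\end{enumerate}
\end{proposition}

\begin{proof}
First let $17/2<s\le29/3$ and $\alpha=2-13/s$. Both $\Delta_1$ and $\Delta_2$ are contracted in $\M_4(\alpha)$, so
\[
H^0\big(\M_4,n(s\lambda-\delta)\big)\subset H^0(\M_4,n\Lambda_s)\subset H^0\big(\M_4(\alpha),n(s\lambda-\delta)\big).
\]
The outer terms are equal. This proves (3). It also shows that every section of $n\Lambda_s$ vanishes to order at least $n$ along $\delta_2$, and so is integral by Theorem~\ref{T:adj}.

Next let $10\le s\le12$. Since $N_{12}$ is semiample on $X$, the restrictions of its pluri-sections have no common zero on $\M_4$, and by \eqref{E:tail} none on $Y_1$. Multiply suitable powers of them by powers of the sections of Lemma~\ref{L:Y1}. This gives integral elements of $R(s)$ with no common zero on $Y_1$. So $R(s)$ is free on $Y_1$, and all its homogeneous elements are integral by Lemma~\ref{L:int}. For $10<s<12$, the morphism $Y_1\to Z(s)$ contracts exactly the curves of degree zero for both $\Lambda_{10}$ and $\Lambda_{12}$. This proves (1).

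Now let $29/3<s<10$. The rings $R(29/3)$ and $R(10)$ are free on $Y_4$, by (3) and Lemma~\ref{L:Y4}, and we have shown that their homogeneous elements are integral. Taking products, we conclude the same for $R(s)$. On $Y_4$, the divisor $\Lambda_s$ is a positive combination of the ample $\Lambda_{29/3}$ and the nef $\Lambda_{10}$, so it is ample. Together with (3) and Theorem~\ref{T:HK}(4), this proves (2).

Finally, the Gieseker--Petri divisor $P$ has class $34\lambda-4\delta_0-14\delta_1-18\delta_2$. So $\Lambda_{17/2}$ is an effective combination of $P$, $\Delta_1$ and $\Delta_2$. All three are contracted in $\M_4(29/60)$, so $Z(17/2)$ is a point. Pencils of $(3,3)$ curves on $\bP^1\times\bP^1$ have $\lambda=4$ and $\delta_0=34$, and they pass through the general point of $\M_4$. This gives the last assertion.
\end{proof}

Combining the proposition with \eqref{E:Si} and Lemma~\ref{L:mmp}(1), we obtain
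\begin{equation}\label{E:SZ}
S_i=Z(s)\qquad\text{for } i\ge1 \text{ and } s_{i+1}<s<s_i .
\end{equation}

\subsection{$J_i$ is normal}
Fix $s$ with $s_{i+1}<s<s_i$, and put $U_i=U\setminus t^{-1}\B(N_s)$. By Lemmas~\ref{L:U} and~\ref{L:mmp}(3), we may regard $U_i$ as a smooth open subset of $J_i$.

\begin{proposition}\label{P:normal}
The complement of $U_i$ in $J_i$ has codimension at least two, and $J_i$ is normal.
\end{proposition}

\begin{proof}
For $i=0$ we have $U_0=U$, and the first assertion holds because $t$ contracts $\Delta_1$ and $\Delta_2$.

Let $i\ge1$, and let $E$ be a prime divisor of $S_i=Z(s)$. Proposition~\ref{P:Z} gives a birational contraction $\M_4\dashrightarrow Y$ such that $R(s)$ is free on $Y$. Since $Y\to Z(s)$ is a birational morphism, $E$ is the birational transform of a prime divisor $E'\subset\M_4$ that is not contracted in $Y$. In particular $E'\ne\Delta_1$, and $E'\ne\Delta_2$ if $s<10$. If $s\ge10$, then $Y=Y_1\to Z(s)$ contracts $\Delta_2$, because $\lambda$ and $\delta_0$ have degree zero on the curves obtained by moving the node along one component. So in every case $E'$ meets $U$.

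As $R(s)$ is free on $Y$, it contains an element $f$ of positive degree that does not vanish on $E'$. Since $f$ is integral, one of the coefficients $t^*G_j$ of its equation does not vanish on $E'$. Thus $E'$ meets $U_i$, which proves the first assertion.

It follows that $J_i$ is regular in codimension one. On a klt variety, the sheaf $\cO(G)$ of a $\bQ$-Cartier Weil divisor $G$ is Cohen--Macaulay, and so is $\cO_G$ if $G$ is effective \cite[Corollary~5.25]{KM}. Hence $J_i$ is normal by Serre's criterion.
\end{proof}

\subsection{Proof of Theorem~\ref{T:ext}}
Let $f$ be a nonzero section of $k\lambda-n\delta_0$ with $n\ge2$, and put $G=kL-nD$. By Proposition~\ref{P:Z}(4) we have $k\ge17n/2$, so that
\[
k-13\ge\tfrac{17}2(n-2)+4 .
\]
Hence
\[
G-J-K_X=(k-13)L-(n-2)D
\]
is a positive multiple of $L$, or of some $N_s$ with $s>17/2$. It is therefore nef and big on some $X_i$. Kawamata--Viehweg vanishing for $\bQ$-Cartier Weil divisors on a klt variety \cite[Theorem~1-2-5, Remark~1-2-6]{KMM} gives $H^1(X_i,\cO(G-J_i))=0$.

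Define $\mathcal Q$ by the exact sequence
\[
0\to\cO_{X_i}(G-J_i)\to\cO_{X_i}(G)\to\mathcal Q\to0 .
\]
The first two sheaves are Cohen--Macaulay, so $\mathcal Q$ is a Cohen--Macaulay sheaf with support $J_i$. On $U_i$ it is the line bundle $k\lambda-n\delta_0$. By Proposition~\ref{P:normal}, the section $f|_{U_i}$ extends to a global section of $\mathcal Q$. By the vanishing of $H^1$, this section lifts to $H^0(X_i,G)=H^0(X,G)$. The lift is a Siegel form whose restriction agrees with $f$ on $U_i$, and hence everywhere. \qed

\subsection{Proof of Theorem~\ref{T:main}}
By Theorem~\ref{T:ext}, the Torelli map induces a closed embedding $Z(s)\hookrightarrow\A_4(s)$. For $s_{i+1}\le s\le s_i$, its image is the image of $J_i$. So (3) follows from Proposition~\ref{P:Z}(3).

For (1), let $17/2<s<12$, and consider the birational map $Z(s+\epsilon)\dashrightarrow Z(s)$ for small $\epsilon>0$. If $s$ is not one of the $s_i$, this map is an isomorphism by \eqref{E:SZ}. If $s=s_{i+1}$, it is the restriction to $J_i$ of the flipping contraction, and it contracts a curve by Lemma~\ref{L:mmp}(2). So $s_2,\dots,s_r$ are exactly the values at which this map is not an isomorphism.

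By Proposition~\ref{P:Z} and Theorem~\ref{T:HK}(5), these values are $9$, $44/5$, $26/3$, $60/7$, and possibly $10$. To see that $10$ occurs, take a general pencil of $(2,3)$ curves on $\bP^1\times\bP^1$, and attach a fixed smooth genus two curve at one of its base points. This gives a curve $\Gamma\subset\Delta_2\setminus\Delta_1$ with $\lambda=2$ and $\delta_0=20$, so
\begin{equation}\label{E:Gamma}
\Lambda_s\cdot\Gamma=2(s-10).
\end{equation}
The morphism $Y_1\to Z(10)$ contracts $\Gamma$, and $Y_1\to Z(10+\epsilon)$ does not. This proves (1), with $r=6$.

By Lemma~\ref{L:mmp}(2), the morphism $X_6\to\A_4(17/2)$ is a divisorial contraction with exceptional locus $J_6$. The image of $J_6$ is the point $Z(17/2)$. The target is $\bQ$-factorial and klt, with Picard number one. On it we have $D\sim8L$, so $-K\sim3L$ is ample. For $8<s<17/2$, the divisor $N_s$ is a positive combination of $N_{17/2}$ and the exceptional divisor, so it has the same model. This proves (2). \qed

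\begin{remark}\label{R:loci}
The proof shows that the flipping locus at slope $s$ is the exceptional locus of $Z(s+\epsilon)\to Z(s)$. It is the closure of the image of the following curves.
\[
\begin{array}{c|l}
s & \text{curves}\\ \hline
12 & \Delta_1\\
10 & \Delta_2,\ \text{and elliptic bridges}\\
9 & \text{hyperelliptic curves, elliptic triboroughs, and}\\
 & \text{tacnodal curves glued at conjugate points}\\
44/5 & \text{cuspidal curves with hyperelliptic normalization}\\
26/3 & \text{nodal curves with hyperelliptic normalization}\\
60/7 & \text{the Gieseker--Petri divisor}
\end{array}
\]
The first row follows from \eqref{E:tail} and Proposition~\ref{P:Z}(1). The second follows from \eqref{E:ten}, since $Y_1\to\M_4(7/10)$ contracts exactly the elliptic bridges \cite{HH2}, and varying a general bridge gives a curve that misses $\Delta_2$. The other rows are read from \cite[Table~1]{ADLW}. The critical slopes $11$, $39/4$ and $29/3$ of $\M_4$ are not critical for $\A_4$.
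\end{remark}

\subsection{Proof of Corollary~\ref{C:base}}
We must find the least $s$ with $x\notin\B(N_s)$. If $x\notin J$, this is $8$, attained by the Schottky form. Otherwise $x=t([C])$ for a stable curve $C$ of compact type. By Theorem~\ref{T:ext}, we have $x\in\B(N_s)$ if and only if $[C]\in\B(\Lambda_s)$.

For the lower bounds, observe that $\B(\Lambda_s)$ contains:
\begin{itemize}
\item $\Delta_1$ if $s<12$, by \eqref{E:tail};
\item $\Delta_2$ if $s<10$, by \eqref{E:Gamma}, since the curves $\Gamma$ sweep out a dense subset of $\Delta_2$;
\item the hyperelliptic locus if $s<9$, since pencils of $(2,5)$ curves on $\bP^1\times\bP^1$ have $\lambda=4$ and $\delta_0=36$;
\item the Gieseker--Petri divisor if $s<60/7$, since $\Lambda_s$ is negative on the curves contracted at $\alpha=29/60$;
\item all of $\M_4$ if $s<17/2$, by Proposition~\ref{P:Z}(4).
\end{itemize}

For the upper bounds, $\B(N_{12})$ is empty, and $\B(\Lambda_{10})=\Delta_1$ by Proposition~\ref{P:Z}(1). By Proposition~\ref{P:Z}(3) and Theorem~\ref{T:HK}(4),(5), the locus $\B(\Lambda_s)$ contains no smooth curve for $s=9+\epsilon$, and no smooth non-hyperelliptic curve for $s=60/7+\epsilon$. We may take $\epsilon=0$ here, because $\B(N_s)$ is constant for $s_{i+1}\le s<s_i$ by Lemma~\ref{L:mmp}(1),(3). Lastly, the product of the even theta constants has slope $17/2$, and it is nonzero at the Jacobian of a smooth canonical curve on a smooth quadric. \qed

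\section{Pluricanonical forms and adjunction}\label{S:adj}

It remains to prove Theorem~\ref{T:adj}. Nothing from \S3 is used here. The idea of extending pluricanonical forms from a divisor by first running a minimal model program on the ambient variety is well known; see for instance \cite{dFH}. In our case the pair $(X,J)$ is not log canonical, so we work directly with forms on $\cM_4$.

\subsection{Forms on the coarse moduli space}
We need a local version of the extension theorem of Harris and Mumford \cite[Theorem~1]{HM}. It rests on their analysis of automorphisms, which we recall.

\begin{theorem}[{\cite[Theorem~2]{HM}}]\label{T:RT}
Let $\phi$ be an automorphism of order $e>1$ of a stable curve $C$ of genus at least four, and let $\zeta$ be a primitive $e$th root of unity. Write the eigenvalues of $\phi$ on $H^0(\Omega_C\otimes\omega_C)$ as $\zeta^{a_j}$ with $0\le a_j<e$. Then $\sum a_j\ge e$, unless $C$ has an elliptic tail and $\phi$ is the identity on the rest of $C$.
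\end{theorem}

In the exceptional case we have $e\le6$, and $\phi$ acts nontrivially on the parameter that smooths the node at which the tail is attached.

\begin{lemma}\label{L:HM}
Let $v$ be a divisorial valuation of $\bC(M_4)$, and let $\omega$ be a rational $m$-canonical form. Suppose that, over a neighbourhood of the generic point of the centre of $v$ in $\M_4$, the form $\omega$ is regular on $\cM_4$ and vanishes to order at least $5m$ along $\delta_1$. Then $\ord_v\omega\ge0$.
\end{lemma}

\begin{proof}
Choose a point $[C]$ of the centre in this neighbourhood. \'Etale locally at $[C]$, the space $\M_4$ is $V/\Aut(C)$, where $V$ is a smooth versal deformation space of $C$. We may assume that the branches of the boundary in $V$ are smooth divisors. Lift $v$ to a divisorial valuation $w$ of $\bC(V)$ whose centre contains $[C]$, and let $e$ be the ramification index. The Hurwitz formula gives
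\[
\ord_w\omega+m=e\,(\ord_v\omega+m).
\]
So we must show that $\ord_w\omega+m\ge em$. If $e=1$, this holds because $V$ is smooth.

Let $e>1$. The inertia group of $w$ is generated by an element $\phi\in\Aut(C)$ of order $e$. It acts trivially on the residue field, and to first order it multiplies a uniformizer by a primitive $e$th root of unity $\zeta$. Choose coordinates $x_1,\dots,x_9$ on $V$ at $[C]$ with $\phi^*x_j=\zeta^{a_j}x_j$ and $0\le a_j<e$. Then $w(x_j)\ge0$ and $w(x_j)\equiv a_j \pmod e$, so $w(x_j)\ge a_j$. Write
\[
\omega=h\,(x_1\cdots x_9)^m\Big(\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_9}{x_9}\Big)^{m}
\]
with $h$ regular. The logarithmic form in brackets has at most a simple pole along $w$. Therefore
\[
\ord_w\omega+m\ge w(h)+m\sum a_j .
\]
If $\sum a_j\ge e$, we are done. Otherwise we are in the exceptional case of Theorem~\ref{T:RT}, and we may take $x_1$ to be the smoothing parameter of the tail. Then $a_1\ge1$, and $x_1^{5m}$ divides $h$. The right hand side is then at least $6m\ge em$.
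\end{proof}

\subsection{Proof of Theorem~\ref{T:adj}}
Let $f$ be the given section of $n\Lambda_s$. Choose $i$ with $s_{i+1}\le s\le s_i$, and let $\nu:S_i\to X_i$ be the natural map. By \eqref{E:Si}, it suffices to show that $f$, as a rational section of $nN_s$ on $S_i$, has no pole along any prime divisor $E\subset S_i$.

Put
\[
m=\frac{n(12-s)}{11},\qquad \ell=\frac{n(2s-13)}{11}.
\]
Both are positive, and $13m+12\ell=ns$ and $2m+\ell=n$. Hence
\begin{equation}\label{E:split}
nN_s=m(K_{X_i}+J_i)+\ell N_{12}.
\end{equation}
After replacing $f$ by a power, we may assume that $m$ and $\ell$ are integers, that both terms of \eqref{E:split} are Cartier on $X_i$, and that $|\ell N_{12}|$ has no base point on $X$.

Let $v=\ord_E$. Choose $a\in H^0(X,\ell N_{12})$ such that $t^*a$ does not vanish on the centre of $v$ in $\M_4$, and put $\omega=f/t^*a$. This is a rational section of
\[
m(13\lambda-2\delta_0)=m(K_{\cM_4}+2\delta_1+2\delta_2),
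\]
and it is regular near the generic point of the centre. There it vanishes to order at least $n(12-s)=11m$ along $\delta_1$, by \eqref{E:tail}, and to order at least $n\ge2m$ along $\delta_2$, by hypothesis. So, as an $m$-canonical form on $\cM_4$, it is regular there and vanishes to order at least $9m$ along $\delta_1$. By Lemma~\ref{L:HM}, it is a regular section of $mK_{S_i}$ at the generic point of $E$.

The Poincar\'e residue gives an isomorphism
\[
\nu^*\cO\big(m(K_{X_i}+J_i)\big)\simeq\cO\big(m(K_{S_i}+\Theta)\big),
\]
in which the different $\Theta$ is effective \cite[\S4.1]{Kol}. We have now identified $13\lambda$ with the canonical bundle of $U\cap M_4$ in two ways: by the residue, and by $K_{\cM_4}=13\lambda-2\delta$. The two identifications differ by a unit on $U\cap M_4$. This unit is constant, because $M_4\setminus U$ has codimension at least two and $H^0(M_4,\cO)=\bC$.

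It follows that $\omega$ is regular along $E$ as a section of $m(K_{X_i}+J_i)$. Since $X\dashrightarrow X_i$ is an isomorphism in codimension one, $a$ is a global section of $\ell N_{12}$ on $X_i$. By \eqref{E:split}, the product $f=\omega\cdot\nu^*a$ is regular along $E$. \qed

\end{document}
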